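# Resummation of the ε Expansion and High-Order Anomalous Scaling of a Passive Scalar in a Frozen Two-Dimensional Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a passive scalar advected by a time-independent ("slow") Gaussian incompressible flow in two dimensions, whose stream function has the spectrum $k^{-2-\varepsilon}$. The $\varepsilon$ expansion of the scaling exponents $\zeta_p$ is known to two loops, and any truncation of it fails at orders $p\sim1/\varepsilon$. We prove that $\varepsilon\zeta_p\to F(p\varepsilon)$ as $\varepsilon\to0$ at any fixed $p\varepsilon>0$, with bounds uniform in the length of the inertial range, and we express $F$ through complete elliptic integrals. The function $F$ passes from the lognormal parabola to the law $\zeta_p\propto p^{2/3}$. Its Taylor series agrees with the one- and two-loop results and supplies the leading large-$p$ term at every further order. The splitting of the anisotropic exponents is also calculated in closed form, by the saddle-point method.

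## I. INTRODUCTION

The small-scale statistics of a scalar $\theta$ stirred by a random flow are described by the structure functions

$$S_p(r)=\langle|\theta({\bf x}+{\bf r})-\theta({\bf x})|^p\rangle\propto r^{\zeta_p}. \tag{1.1}$$

A nonlinear dependence of $\zeta_p$ on $p$ is called anomalous scaling. For Gaussian velocity ensembles the exponents can be expanded in a small parameter, but the expansion is not uniform in $p$.

Adzhemyan, Antonov and Vasil'ev [1] used the renormalization group (RG) to identify the anomalous part of $\zeta_{2n}$ with the critical dimension of the $n$th power of the dissipation rate. They treated two ensembles. For Kraichnan's rapid-change ensemble [2], where the anomaly had been found in [3], they reached second order; the third order followed in [4]. For a "slow", time-independent velocity they obtained the first order. They also observed that higher orders bring higher powers of $n$. Even the sign of the anomaly at large $n$ therefore requires a resummation at $n\varepsilon\simeq1$, which they left open.

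Here we perform this resummation for the slow ensemble in two dimensions. The velocity is ${\bf v}=(-\partial_2\psi,\partial_1\psi)$, and the Gaussian stream function $\psi$ has spectral density $D_0k^{-2-\varepsilon}$ with respect to $d{\bf k}/(2\pi)^2$. Our $\varepsilon$ is the parameter $\tilde\varepsilon$ of [1]. The scalar is maintained by an imposed gradient:

$$\nu\Delta\theta=\{\psi,\theta\}\ \ \text{in }Q_1,\qquad \theta=x_1\ \ \text{on }\partial Q_1. \tag{1.2}$$

Here $\{\psi,\theta\}=\partial_1\psi\,\partial_2\theta-\partial_2\psi\,\partial_1\theta$, and $Q_\ell$ is the square of side $\ell$ centered at the origin. In (1.1) we take ${\bf x}=0$ and ${\bf r}=(r,0)$. We choose the unit of time so that $D_0=2\pi\varepsilon$. The eddy diffusivity at scale $r$ is then close to $r^{\varepsilon/2}$, and the inertial range is $\nu\ll r^{\varepsilon/2}$, $r\ll1$.

The highest-order perturbative result that we know for this ensemble is the two-loop calculation of Adzhemyan, Antonov and Honkonen [5]. Their Eqs. (3.11), (4.1) and (4.5) give, in two dimensions and in the sector of angular momentum $l$,

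$$\zeta_{p,l}=p\Big(1-\frac\varepsilon4\Big)+\frac{\varepsilon}{16}\big[3l^2-p(p-2)\big]+\frac{\varepsilon^2}{256}\big[p(p-2)(p-7)-3l^2(3p-1)\big]+O(\varepsilon^3), \tag{1.3}$$

with $\zeta_p=\zeta_{p,0}$. On the rigorous side, Armstrong, Bou-Rabee and Kuusi [6] established the renormalization of the diffusivity at small $\varepsilon$. Armstrong and Zahedi [7] then proved the one-loop, or lognormal, law for problem (1.2) and for $p$ up to nearly $\varepsilon^{-1/2}$. Their theorem covers all dimensions and non-Gaussian flows.

Our main result concerns $p\sim1/\varepsilon$. *For every $\lambda>0$ and $\eta>0$ there are positive constants $\varepsilon_0,r_0,C$ such that*

$$e^{-C/\varepsilon}\,r^{[F(\lambda)+\eta]/\varepsilon}\le S_{\lambda/\varepsilon}(r)\le e^{C/\varepsilon}\,r^{[F(\lambda)-\eta]/\varepsilon} \tag{1.4}$$

*for all $0<\varepsilon<\varepsilon_0$, $r<r_0$ and $0<\nu\le\varepsilon r^{\varepsilon/2}$. The function $F$ is given parametrically by*

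$$\lambda=\frac{4b}{3}\,\frac{2m(2\omega-1)+(1-\omega)(2-3\omega)}{(2\omega-1)^{3/2}},\qquad F=2b^2\Big[m+\frac{(1-\omega)^2}{2\omega-1}\Big]. \tag{1.5}$$

Here $b=2K(m)/\pi$ and $\omega=E(m)/K(m)$, where $K,E$ are the complete elliptic integrals. The parameter ranges over $0<m<m_*$, and $m_*=0.826\ldots$ is the root of $2E=K$.

The constants in (1.4) do not depend on $r$ or $\nu$. One may therefore first let $\nu\to0$ and $r\to0$ at fixed $\varepsilon$, and conclude that

$$\lim_{\varepsilon\to0}\varepsilon\,\zeta_{\lambda/\varepsilon}=F(\lambda). \tag{1.6}$$

This holds whether $\zeta_p$ is defined by the upper or the lower limit of $\ln S_p/\ln r$. The two ends of (1.5) are

$$F=\lambda-\frac{\lambda^2}{2^4}+\frac{\lambda^3}{2^8}+\frac{5\lambda^4}{2^{13}}-\frac{51\lambda^5}{2^{18}}-\frac{5\lambda^6}{2^{19}}+\dots\quad(\lambda\to0), \tag{1.7}$$

$$F\simeq\tfrac12\,[2K(m_*)/\pi]^{4/3}(3\lambda)^{2/3}\approx1.750\,\lambda^{2/3}\quad(\lambda\to\infty). \tag{1.8}$$

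The idea that high moments are governed by an optimal flow comes from the instanton studies of the rapid-change model [8]. Resummation at fixed $n\varepsilon$ has been developed for the $\phi^4$ model [9], where elliptic functions also occur [10]. To prove that our optimal flow is a global optimum we adapt an argument of Piccinini and Spagnolo [11]. Small scales are controlled by two theorems of [6], stated below.

The paper is organized as follows. Section II derives the equation obeyed by the scalar in a strong fluctuation of the flow. Section III finds the optimal fluctuation, and Sec. IV proves (1.4). Section V compares the result with (1.3) and treats tensor operators. Section VI discusses its scope.

## II. RENORMALIZED DIFFUSIVITY AND THE LIMIT EQUATION

Solutions are understood in the weak sense, through the form

$$a_\psi(u,w)=\int\big(\nu\nabla u\cdot\nabla w+\psi\{u,w\}\big)\,d{\bf x}.$$

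They obey the maximum principle and do not change when a constant is added to $\psi$. The adjoint equation is obtained by $\psi\to-\psi$. The substitution

$$\psi\to R^{-\varepsilon/2}\psi(R\,\cdot),\qquad\nu\to R^{-\varepsilon/2}\nu \tag{2.1}$$

maps scale $R$ to scale 1 and preserves the law of $\psi$ modulo constants. It thus suffices to work at unit scale with $\nu\le\varepsilon$. All estimates are uniform in such $\nu$, and $o(1)$ refers to $\varepsilon\to0$.

Modulo constants we can write

$$\psi({\bf x})=\int s^{(\varepsilon-3)/2}\,\kappa\big(({\bf x}-{\bf y})/s\big)\,d\mathcal W({\bf y},s). \tag{2.2}$$

Here $\mathcal W$ is white noise, and $\kappa$ is a smooth radial function of size $\sqrt\varepsilon$ supported in the disc of radius $1/2$. The ranges $3^{n-1}<s\le3^n$ define independent, smooth shells $\psi_n$ with finite range of dependence.

After multiplication by a constant, these shells satisfy the assumptions of [6], with Hurst exponent $\varepsilon/2$. The disorder strength $c_*$ of that paper is $\langle\psi_0^2\rangle/(2\ln3)=[1+O(\varepsilon)]D_0/4\pi$. In our units, Theorems B and C of [6] give the following.

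Let $Q$ be a square whose side $\ell$ is a power of 3, let $Q'$ be its middle third, and let $[\,\cdot\,]_\alpha$ be the Hölder seminorm. There are a number $\sigma=[1+o(1)](\nu^2+\ell^\varepsilon)^{1/2}$ and random variables $\mathsf E(Q),\mathsf H(Q)$ such that solutions of $-\nu\Delta u+\{\psi,u\}=\nabla\cdot{\bf g}$ in $Q$ satisfy

$$\|u-\bar u\|_\infty\le\mathsf E(Q)\big(\ell|\nabla u_0|+\sigma^{-1}\ell^{3/2}[{\bf g}]_{1/2}\big), \tag{2.3}$$

$$\ell^{3/4}[u]_{3/4,Q'}\le\mathsf H(Q)\big(\|u\|_\infty+\sigma^{-1}\ell^{3/2}[{\bf g}]_{1/2}\big). \tag{2.4}$$

In (2.3), $u$ has affine boundary data $u_0$, and $\bar u$ solves $-\sigma\Delta\bar u=\nabla\cdot{\bf g}$ with the same data. The bound (2.4) does not involve the boundary data, and extends by density to all weak solutions. For small $\varepsilon$,

$$\langle\mathsf E\rangle\le C\varepsilon^{1/2}|\ln\varepsilon|^{7/2},\qquad P(\mathsf H>A)\le C(C/A)^{c/\varepsilon}\quad(A\ge C). \tag{2.5}$$

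We take $\mathsf E,\mathsf H$ to be the best constants, so that they are functions of $\psi$. Fix a large $A$, and call $\psi$ *typical* if both $\psi$ and $-\psi$ satisfy the following conditions:

1. $\mathsf E(Q_1),\mathsf E(Q_9)\le\varepsilon^{1/4}$ and $\mathsf H(Q_9)\le A$.
2. $\mathsf H(Q)\le A\ell^{-1/2}$ for every square of side $\ell=3^{-k}$, $k\ge0$, centered at a point of $(\ell/3)\mathbb Z^2$ in the unit disc.

By (2.5) and a union bound, $\psi$ is typical with probability $1-o(1)$.

A shift $\psi\to\psi+\Psi$ has the Gaussian weight $\exp[-I(\Psi)/\varepsilon]$, where

$$I(\Psi)=\frac1{4\pi}\int|(-\Delta)^{\varepsilon/4}\nabla\Psi|^2\,d{\bf x}. \tag{2.6}$$

More precisely, its Cameron–Martin norm is $\|\Psi\|^2=2I(\Psi)/\varepsilon$. For a fixed bounded region $\Omega$,

$$\frac1{4\pi}\int_\Omega|\nabla\Psi|^2\le[1+o(1)]\,I(\Psi). \tag{2.7}$$

Indeed, wave numbers below $k_0$ contribute at most $Ck_0^{1-\varepsilon/2}I^{1/2}$ to $\sup|\nabla\Psi|$. The others contribute at most $k_0^{-\varepsilon/2}(4\pi I)^{1/2}$ to the $L^2$ norm. It remains to take $k_0=\varepsilon$.

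We now show that a typical background acts as a unit diffusivity, even after a shift with $I(\Psi)\sim1$. We use the coordinates $\tau=\ln|{\bf x}|$ and $\varphi=\arg{\bf x}$. Subscripts $\tau,\varphi$ denote derivatives, and a bar denotes the average over $\varphi$.

**Statement 1.** *Let $\varepsilon\to0$ along a sequence, with $\psi$ typical for each $\varepsilon$. Let $\mathbb A$ be a fixed annulus in the unit disc, centered at the origin, and let continuous functions $\Psi_\varepsilon$ converge weakly to $\Psi$ in $H^1(\mathbb A)$. Let $u_\varepsilon$ be solutions in the disc bounded by the outer circle of $\mathbb A$, for continuous stream functions equal to $\psi+\Psi_\varepsilon$ in $\mathbb A$. Suppose that $|u_\varepsilon|\le1$ and that $u_\varepsilon$ is locally bounded in $C^{3/4}(\mathbb A)$. Then a subsequence converges locally uniformly in $\mathbb A$ to a solution $U\in H^1_{\rm loc}$ of*

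$$\Delta U=\{\Psi,U\},\quad\text{that is,}\quad U_{\tau\tau}+U_{\varphi\varphi}+\Psi_\varphi U_\tau-\Psi_\tau U_\varphi=0. \tag{2.8}$$

*With $q=\Psi_\varphi$, on almost every circle*

$$\overline{U_\tau+qU}=0,\qquad\mathcal E(\tau)\equiv\overline{UU_\tau+qU^2/2}\ge0. \tag{2.9}$$

To prove this, extract a locally uniform limit $U$. Let $z$ be one of $u_\varepsilon,-u_\varepsilon,u_\varepsilon^2$, and let $Z$ be its limit. Each such $z$ is a subsolution. Let $0\le\chi\le1$ be smooth, supported inside the outer circle, and identically 0 or identically 1 near the closed inner disc.

Solve $a_\psi(\,\cdot\,,w)=-\sigma\int(\,\cdot\,)\Delta\chi$ in $Q_9$ with zero boundary data. By (2.3) and (2.4), $w\to\chi$ uniformly, and $w$ is bounded in $C^{3/4}$ on the unit disc. For small $\delta>0$ set

$$\tilde w=(w-\delta)_+-(w-1+\delta)_+.$$

For small $\varepsilon$ this is a nonnegative test function whose gradient is supported in a fixed compact part of $\mathbb A$. Hence

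$$a_\psi(z,\tilde w)+\int\Psi_\varepsilon\{z,\tilde w\}\le0. \tag{2.10}$$

For a smooth convex $G$ vanishing below $\delta$, the chain rule gives

$$a_\psi(z,G(w))=-\sigma\int zG'(w)\Delta\chi-\nu\int zG''(w)|\nabla w|^2.$$

The same identity with $z=1$ bounds the modulus of the last term by $\sigma|\int G'(w)\Delta\chi|$. Letting $G$ tend to $(\,\cdot-s)_+$, we find

$$\Big|a_\psi\big(z,(w-s)_+\big)+\sigma\int_{w>s}z\Delta\chi\Big|\le\sigma\Big|\int_{w>s}\Delta\chi\Big|.$$

Now $\int\Delta\chi=0$, and $\Delta\chi=0$ almost everywhere on the sets $\chi=0$ and $\chi=1$. Taking $s=\delta$ and $s=1-\delta$ shows that the first term of (2.10) equals $-\sigma\int z\Delta\chi$, up to an error that vanishes with $\delta$.

For the second term we use the estimate

$$\Big|\int\Psi\{z,w\}\Big|\le C\|\Psi\|_{H^{3/4}}\|z\|_{C^{2/3}}\|w\|_{C^{2/3}}, \tag{2.11}$$

for functions cut off to a fixed compact set. It follows by the extension method of [12]. Mollify the three functions at scale $t$. The integral equals, up to sign, the integral of their Jacobian in the variables $({\bf x},t)$ over $t>0$. The three gradients are $O(t^{-1/4})$ in $L^2$, $O(t^{-1/3})$ and $O(t^{-1/3})$. Their product is integrable at $t=0$, and large $t$ causes no difficulty.

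Our sequences converge strongly in the norms of (2.11), by compactness of the embeddings. Letting $\varepsilon\to0$ and then $\delta\to0$ in (2.10), we obtain

$$\int Z\big(-\Delta\chi+\{\chi,\Psi\}\big)\le0.$$

For $Z=\pm U$ and $\chi$ supported in $\mathbb A$, this is (2.8) in the sense of distributions. Its right side is the divergence of an $L^2$ field, so $U\in H^1_{\rm loc}$. For radial decreasing $\chi$ we get $\overline{Z_\tau+qZ}\ge0$, which gives (2.9). This proves the statement. The derivation of (2.8) is local and applies in any subdomain of the unit disc.

For smooth shifts the Hölder hypothesis is automatic.

**Statement 2.** *Let $\psi$ be typical, and let $|u|\le1$ be a solution for $\psi+\Psi$ in a subdomain $\Omega$ of the unit disc. On compact parts of $\Omega$, the $C^{3/4}$ norm of $u$ is bounded in terms of $\|\nabla\Psi\|_{C^1}$, uniformly in $\varepsilon$ and $\nu$.*

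Indeed, $u$ solves the equation for $\psi$ with ${\bf g}=u\,(\partial_2\Psi,-\partial_1\Psi)$. Consider the squares of side $3^{-k}$ in condition 2 whose centers lie in $\Omega$ at distance at least $10\cdot3^{-k}$ from $\partial\Omega$. Let $N_k$ be the largest value of $[u]_{3/4,Q'}$ among them. Each such square is tiled by 81 middle thirds of such squares of the next generation. For $\varepsilon\le1/4$, Eq. (2.4) therefore gives

$$N_k\le C\big(3^{5k/4}+3^{-k/8}N_{k+1}\big).$$

Interior regularity for continuous coefficients gives $N_k=O(3^k)$, with a constant depending on $\nu$ and $\psi$. Iterate from any $k$ with $C3^{-k/8}\le1/9$. That constant drops out, and $N_k\le C'3^{5k/4}$, as required.

## III. THE OPTIMAL FLOW AND ITS SCALING EXPONENT

Let $\Psi=\Phi(\varphi)$, so that $q=\Phi'$ has zero mean. Equation (2.8) has the solution $e^{s\tau}f(\varphi)$ if

$$f''+(s^2+sq)f=0,\qquad f(\varphi+2\pi)=f(\varphi). \tag{3.1}$$

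All such exponents $s$ are real, since they solve $s^2\overline{|f|^2}+s\,\overline{q|f|^2}=\overline{|f'|^2}$.

For any $q\in L^2$ with zero mean, let $\Lambda_0(s)<\Lambda_1(s)\le\Lambda_2(s)\le\dots$ be the periodic eigenvalues of $-\partial_\varphi^2-s^2-sq$. A constant trial function shows that $\Lambda_0<0$ for $s>0$. If an eigenvalue vanishes at some $s>0$, its eigenfunction satisfies

$$\overline{(2s+q)f^2}=s\,\overline{f^2}+\overline{f'^2}/s>0. \tag{3.2}$$

Eigenvalues thus cross zero only downward. Since $\Lambda_1(0)=1$ and $\Lambda_1\to-\infty$ as $s\to\infty$, the function $\Lambda_1$ has exactly one positive zero $h(q)$. This is the smallest positive exponent in (3.1).

The action (2.7) of this flow is $\overline{q^2}/2$ per unit of $\tau$. Accordingly we define

$$F(\lambda)=\min_{\bar q=0}\big[\lambda h(q)+\overline{q^2}/2\big]. \tag{3.3}$$

We first evaluate (3.3), and then show that flows depending on $\tau$ cannot do better.

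Eigenvalues, and hence $h(q)$, are continuous under weak $L^2$ convergence, so a minimizer exists. Let $f$ be a corresponding solution of (3.1) with $s=h$. First-order perturbation theory gives, for both signs of $t$,

$$h(q+t\,\delta q)\le h-t\,h\,\overline{\delta q\,f^2}\Big/\overline{(2h+q)f^2}+o(t).$$

The inequality allows for a degeneracy $\Lambda_1=\Lambda_2$, in which case $\Lambda_1$ follows the lower branch. Minimality then requires

$$q=\lambda h\,\big(f^2-\overline{f^2}\big)\Big/\overline{(2h+q)f^2}. \tag{3.4}$$

As is familiar from extremal eigenvalue problems [13], Eq. (3.1) becomes a nonlinear oscillator equation. Here it is cubic, with a positive coefficient by (3.2). By Sturm's theorem $f$ has exactly two zeros per period. Up to rotation and normalization, therefore,

$$f=\sqrt m\,{\rm cn}(b\varphi\,|\,m),\qquad h^2+hq=b^2\big[2\,{\rm dn}^2(b\varphi\,|\,m)-1\big], \tag{3.5}$$

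with $0<m<1$ and $b=2K/\pi$. The averages we need are

$$\overline{{\rm dn}^2}=\omega,\qquad\mu\equiv\overline{f^2}=\omega-1+m,\qquad v\equiv\overline{{\rm dn}^4}-\omega^2=\frac{2(2-m)\omega-1+m}3-\omega^2.$$

The condition $\bar q=0$ and Eq. (3.4) yield

$$h=b\sqrt{2\omega-1},\qquad\overline{q^2}=\frac{4b^4v}{h^2},\qquad\lambda=\frac{4b^2(h^2\mu+b^2v)}{h^3}. \tag{3.6}$$

In particular $m<m_*$. Substitution into $F=\lambda h+\overline{q^2}/2$ gives (1.5).

It remains to check that $\lambda$ determines $m$. Put $t=2(1-\omega)$, so that $\mu=m-t/2$. Then

$$\lambda=\frac b{3\sqrt{1-t}}\Big[8m-2t+\frac{t^2}{1-t}\Big],\qquad\frac{dt}{dm}=1+\frac{\mu^2}{m(1-m)}.$$

The second relation gives $t\ge m$ and hence $0<\mu\le m/2$. It follows that $dt/dm<4$ for $m<12/13$, a range that includes $m_*$. So $\lambda$ increases strictly from 0 to $\infty$ on $(0,m_*)$, and the minimizer is unique up to rotation. Also $F'(\lambda)=h$.

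For the optimal $q$ and $s=h$, the three lowest periodic eigenfunctions are dn, cn and sn. Their eigenvalues are $b^2(m-1)$, 0 and $b^2m$. The exponent $h$ is therefore simple, and by (3.2) it has no logarithmic partner. Write

$$V({\bf x})=|{\bf x}|^h\,{\rm cn}(b\varphi\,|\,m).$$

The standard expansion near a conical point [14] now gives constants $h'>h$ and $C_1$ with the following property. Every bounded solution of (2.8) with $\Psi=\Phi$ in the punctured unit disc satisfies

$$|U-c-aV|\le C_1\|U\|_\infty|{\bf x}|^{h'},\qquad|a|\le C_1\|U\|_\infty, \tag{3.7}$$

for some constants $c,a$.

We turn to an arbitrary $\Psi$ on the annulus $-T<\tau<0$, subject to $(4\pi)^{-1}\int|\nabla\Psi|^2\le W$. Let $|U|\le1$ obey (2.8) and (2.9). Multiplying (2.8) by $U$ gives

$$\mathcal E'=\overline{U_\tau^2+U_\varphi^2}.$$

Fix $\tau$ and put $h=h(q(\tau,\cdot))$. By the first relation (2.9), subtracting a constant from $U$ does not change $\mathcal E$. Choose the constant so that $U(\tau,\cdot)$ is orthogonal to the positive eigenfunction belonging to $\Lambda_0(h)$. Since $\Lambda_1(h)=0$,

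$$\overline{U_\varphi^2}\ge\overline{(h^2+hq)U^2}.$$

Adding $\overline{U_\tau^2}\ge2h\overline{UU_\tau}-h^2\overline{U^2}$, and using (3.3) and $\mathcal E\ge0$, we obtain

$$\mathcal E'\ge2h\mathcal E\ge\frac2\lambda\big[F(\lambda)-\overline{q^2}/2\big]\mathcal E. \tag{3.8}$$

This inequality holds on each circle separately, which is why dependence on $\tau$ brings no gain.

The function $\mathcal E$ is nondecreasing. Integrating its definition over $-2<\tau<-1$ gives $\mathcal E(-2)\le1+W$. At the other end, some circle with $1-T<\tau<2-T$ has $\overline{U_\varphi^2}\le\mathcal E(2-T)$. Since $\int\overline{q^2}\,d\tau/2\le W$, integration of (3.8) bounds the oscillation of $U$ on that circle by

$$d(W)=\pi(1+W)^{1/2}\exp\big\{[W-(T-4)F(\lambda)]/\lambda\big\}. \tag{3.9}$$

## IV. ANOMALOUS SCALING OF THE HIGH-ORDER STRUCTURE FUNCTIONS

Throughout this section $p=\lambda/\varepsilon$.

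**Upper bound on one block of scales.** Fix a large $T$ and let $\mathbb A^+$ be the annulus $-T-1<\tau<1$. Consider all solutions $0\le u\le1$ in the disc $\tau<1$, for all continuous stream functions that agree with $\psi$ in $\mathbb A^+$. Let $D\le1$ be the supremum of their oscillations in the disc $\tau<-T$. It depends only on $\psi$ in $\mathbb A^+$, modulo constants.

For every fixed $W\ge0$ and small $\varepsilon$,

$$P\big(D>2d(W)\big)\le2e^{-W/\varepsilon}. \tag{4.1}$$

To see this, apply Borell's inequality [15] to the typical fields, which have probability at least $1/2$. Outside an event of probability $e^{-W/\varepsilon}$, the field $\psi$ is the sum of a typical field and a shift with $I\le W$.

Next, cover $-T\le\tau\le0$ by the middle thirds of finitely many squares contained in $\mathbb A^+$. By (2.5), outside another event of probability $e^{-W/\varepsilon}$, their constants $\mathsf H$ for the field $\psi$ itself are bounded in terms of $W$ and $T$.

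Suppose that $D>2d(W)$ occurred outside both events along a sequence $\varepsilon\to0$. By (2.7) and Statement 1, the offending solutions would have a subsequence converging to a function obeying (3.9). The maximum principle would then bound their inner oscillations by $d(W)+o(1)$. This contradiction proves (4.1).

Split the range of $D$ at the values $2d(W)$, for $W=0,1,\dots,\lceil TF(\lambda)\rceil$. The factor $e^{W/\varepsilon}$ in $d(W)^p$ cancels against (4.1). Hence, for small $\varepsilon$,

$$\varepsilon\ln\langle D^p\rangle\le-TF(\lambda)+C_\lambda\ln T. \tag{4.2}$$

**Upper bound on many blocks.** Let $D_j$ be the same quantity for the annulus $r_j\mathbb A^+$, where $r_j=\exp[-j(T+\sqrt T)]$. Then

$$S_p(r)\le\Big\langle\prod_jD_j^p\Big\rangle,$$

with the product over all $j\ge1$ such that $r_je^{-T}\ge r$.

We use the Gaussian Hölder inequality [16]. Suppose that all linear functionals $\xi_j$ of jointly Gaussian variables $X_j$ satisfy

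$${\rm Var}\sum\xi_j\le\beta\sum{\rm Var}\,\xi_j. \tag{4.3}$$

Then $\langle\prod f_j(X_j)\rangle\le\prod\langle f_j^\beta\rangle^{1/\beta}$ for bounded $f_j\ge0$. The finite-dimensional statement extends to fields by martingale convergence.

To verify (4.3), let $\xi=\int f\psi$ and $\xi'=\int f'\psi$. Here $f,f'$ have zero integral and are supported in $|{\bf x}|<\varrho\ll1$ and $|{\bf x}|>1$, respectively. Normalize $\xi$ and $\xi'$ to unit variance. Then $|\int f\Psi|\le\|\Psi\|$ for every shift $\Psi$, and likewise for $f'$.

Up to a constant, $\Gamma({\bf x})=\langle\psi({\bf x})\xi'\rangle$ is the convolution of $f'$ with $-[1+o(1)]|{\bf x}|^\varepsilon$. For $|{\bf x}|<1/2$, take the first and second derivatives of this kernel and cut them off smoothly inside the unit disc. The resulting functions have Cameron–Martin norm $O(\sqrt\varepsilon)$. Hence $|\nabla\Gamma|+|\nabla^2\Gamma|\le C\sqrt\varepsilon$ for $|{\bf x}|<1/2$.

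The function $\Gamma-\Gamma(0)$, cut off smoothly at radius $2\varrho$, consequently has norm at most $C\varrho^{1-\varepsilon/2}$. Thus $|\langle\xi\xi'\rangle|=|\int f\Gamma|\le C\varrho^{1/2}$.

By scaling, the correlation between blocks $j\ne k$ is at most $C\exp(-|j-k|\sqrt T/2)$. So (4.3) holds with $\beta=1+Ce^{-\sqrt T/2}$. Since $D_j\le1$, Eq. (4.2) gives

$$\varepsilon\ln S_p(r)\le-\frac{TF(\lambda)-C_\lambda\ln T}{\beta\,(T+\sqrt T)}\,\ln\frac1r+C.$$

For large $T$ this is the upper bound in (1.4).

**Lower bound on one block of scales.** We now impose the optimal flow $\Phi$ of Sec. III, chosen odd in $\varphi$, and show that the random background does not destroy the mode $V$.

Fix a small $\rho$ with $C_1\rho^{h'-h}\le1/4$. Then fix a small $\delta\le\min(\rho^h/4,\,1/2C_1)$. We say that $u$ has the property $\mathcal C(R,a)$ if

$$|u-c-a'V|\le\delta a'R^h\ \ \text{in }|{\bf x}|<R,\qquad\text{for some }c\text{ and some }a'\ge a>0.$$

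There are $\rho',\delta'>0$ such that, for small $\varepsilon$ and typical $\psi$,

$$\mathcal C(1,a)\ \Longrightarrow\ \mathcal C\big(\rho,(1-C_1\delta)a\big). \tag{4.4}$$

This holds for every solution in the unit disc whose stream function equals $\psi+\Psi$ in $\rho'<|{\bf x}|<1$, with $\|\nabla(\Psi-\Phi)\|_{C^1}\le\delta'$ there.

Otherwise there would be counterexamples with $\rho',\delta',\varepsilon\to0$, which we normalize by $c=0$, $a'=1$. By Statements 1 and 2, a subsequence converges in the punctured disc to a solution $U$ of (2.8), with $\Psi=\Phi$ and $|U-V|\le\delta$. By (3.7), $U$ is continuous at the origin. The maximum principle then makes the convergence uniform near the origin as well. Applied to $U-V$, Eq. (3.7) changes the coefficient of $V$ by at most $C_1\delta$ and leaves a remainder at most $\delta\rho^h/4$ in $|{\bf x}|<\rho$. This gives (4.4) with room to spare, a contradiction.

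**The outermost block.** Let $\chi_0$ be a smooth radial function equal to 1 for $|{\bf x}|\le1/8$ and to 0 for $|{\bf x}|\ge1/4$. Our shift is

$$\Psi_*=|{\bf x}|^{\varepsilon/2}\,\Phi(\varphi)\big[\chi_0({\bf x})-\chi_0(3^N{\bf x})\big],$$

where $N$ is the least integer with $3^{-N}\le\rho'r$.

There are $R_0,a_0>0$ with the following property, once $\rho'$ and $\varepsilon$ are small. If $\psi$ is typical and the stream function equals $\psi+\Psi_*$ for $|{\bf x}|>\rho'$, then the solution of (1.2) satisfies $\mathcal C(R_0,a_0)$.

Again let $\rho',\varepsilon\to0$, and take a limit $U$. It solves (2.8) with $\Psi=\Phi\chi_0$. To see that it retains the boundary value $x_1$, use as barriers in $|{\bf x}|>1/4$ the solutions for $\psi$ with the same boundary data and large smooth sources of either sign in $|{\bf x}|<1/4$. These converge uniformly by (2.3).

The limit equation is symmetric under $x_1\to-x_1$. By the maximum principle, the odd part of $U$ is uniquely determined and positive for $x_1>0$. By Hopf's lemma it exceeds a positive multiple of $V$ on the half-circle of radius $1/8$, and hence in the half-disc. The coefficient of $V$ in (3.7) is therefore a fixed positive number. The claim follows for small $R_0$.

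**Lower bound on many blocks.** We may take $\rho,\rho',R_0$ to be powers of $1/3$, and we put $R_j=R_0\rho^j$. We need (4.4) at all scales $R_j\ge r$ simultaneously.

Let $\psi^{(j)}$ be the part of (2.2) with $s\le\rho'R_j$. Consider the following events.

1. The conclusion of the preceding step holds in the outermost block.
2. For a given $j$, and after the rescaling (2.1) by $R_j$, implication (4.4) holds with $\psi^{(j)}$ in place of $\psi$ and $\delta'/2$ in place of $\delta'$.
3. For a given $n$ with $\rho'r<3^n\le1$, the shell $\psi_n$, rescaled by $3^n$, has $\|\nabla\psi_n\|_{C^1}\le\varepsilon^{1/4}$ in the disc of radius $1/\rho'$.
4. The sum of the shells with $n>0$ obeys the same bound in $Q_1$.

Each event has probability $1-o(1)$. For the second kind, this is because the rescaled $\psi$ is typical, and the rescaled $\psi-\psi^{(j)}$ has gradient of $C^1$ norm below $\delta'/2$, with probability $1-o(1)$.

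An event of the second or third kind depends only on the noise in a region where $|{\bf y}|+s$ is comparable to $R_j$ or to $3^n$. The other two depend only on $|{\bf y}|+s\ge\rho'$. Each event is thus independent of the family of all but a bounded number of the others. There are $O(\ln(1/r))$ events in all. By the Lovász local lemma [17], for small $\varepsilon$ they occur together with probability at least $r^{C_2}$, where $C_2$ does not depend on $\varepsilon$.

On this intersection the larger shells contribute a geometric series of size $O(\varepsilon^{1/4})$ in each block. Hence (4.4) applies to $\psi+\Psi_*$ at every step. Take $\delta$ small in terms of $\eta$, and use $\mathcal C$ at the last scale $R_j\ge r$, recalling that $\delta\le\rho^h/4$. The solution for $\psi+\Psi_*$ then satisfies

$$|\theta(r,0)-\theta(0,0)|\ge c\,r^{h+\eta}. \tag{4.5}$$

It remains to pay for the shift. The function $\Psi_*$ is a sum of $N$ copies of one smooth compactly supported function, rescaled as in (2.1) by $3^{-k}$. The cross terms in $I(\Psi_*)$ depend only on $k-k'$, and their Fourier representation bounds them by $C9^{-|k-k'|}$. As $\varepsilon\to0$ they tend to the corresponding Dirichlet integrals. Therefore

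$$I(\Psi_*)\le\big[\overline{q^2}/2+o(1)\big]\ln(1/r)+C.$$

Let $\mathcal A$ be the set of stream functions for which (4.5) holds. The Cameron–Martin formula and Hölder's inequality give, for any $\beta>1$,

$$P(\psi\in\mathcal A)\ge P(\psi+\Psi_*\in\mathcal A)^\beta\exp\Big[-\frac\beta{\beta-1}\frac{I(\Psi_*)}\varepsilon\Big].$$

With $\beta=\varepsilon^{-1/2}$ we obtain

$$\varepsilon\ln S_p(r)\ge-\big[\lambda(h+\eta)+\overline{q^2}/2+o(1)\big]\ln(1/r)-C.$$

Since $\lambda h+\overline{q^2}/2=F(\lambda)$ and $\eta$ is arbitrary, the proof of (1.4) is complete.

## V. COMPARISON WITH THE ε EXPANSION AND TENSOR OPERATORS

Let $\mathsf q$ be the elliptic nome. The Fourier series of ${\rm dn}^2$ gives

$$hq=16\sum_{k\ge1}\frac{k\,\mathsf q^k\cos2k\varphi}{1-\mathsf q^{2k}},\qquad h^2=1-8\mathsf q-8\mathsf q^2-32\mathsf q^3-40\mathsf q^4-48\mathsf q^5-\dots$$

Eliminating $\mathsf q$ in favor of $z=(1-h)/4$, we find

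$$\overline{q^2}/2=64\,(z^2+2z^3+19z^4+72z^5+348z^6+\dots).$$

The minimization (3.3) then gives (1.7). Equation (1.8) follows from (1.5) as $\omega\to1/2$.

The rest of this section is at the level of rigor of the perturbative RG, and is not needed for (1.4). The $k$-loop term of the critical dimension is a polynomial of degree $k+1$ in the number of fields. Its leading coefficient comes from the tree diagrams, which the saddle point sums [9]. For the dimensions $\tilde\Delta_n$ of [1], with $p=2n$, Eq. (1.7) gives the highest power of $n$ at each order:

$$\tilde\Delta_n\simeq-\frac{n^2\varepsilon}4+\frac{n^3\varepsilon^2}{32}+\frac{5n^4\varepsilon^3}{512}-\frac{51n^5\varepsilon^4}{8192}-\frac{5n^6\varepsilon^5}{8192}+\dots \tag{5.1}$$

The first term agrees with [1] and the second with (1.3). The next three belong to three, four and five loops.

An operator of angular momentum $l$ also responds to the rotation of the flow pattern from one scale to the next. Its saddle point is a spiral of imaginary pitch,

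$$U=e^{s\tau}f(\varphi-i\beta\tau),\qquad\Psi=i\alpha\tau+\Phi(\varphi-i\beta\tau).$$

With $c=1-\beta^2$, the quantity $\varepsilon\zeta_{p,l}$ is the stationary value of

$$\lambda s+\varepsilon l\beta-\alpha^2/2+c\,\overline{\Phi'^2}/2. \tag{5.2}$$

Put $k=(2s\beta+\alpha)/2c$ and $f=e^{ik\varphi}u$. Equation (2.8) becomes

$$u''+\big(s^2/c+k^2+s\Phi'/c\big)u=0,$$

where $u$ is a Bloch function with quasimomentum $-k$.

To second order in $\varepsilon l$, stationarity allows us to hold the potential $s\Phi'/c$ at its value $hq$ from Sec. III. The band-edge eigenvalue then shifts by

$$k^2\Big/\big(\overline{{\rm cn}^2}\;\overline{{\rm cn}^{-2}}\big)=-Mk^2,\qquad M=m(1-m)/\mu^2.$$

Here the second average is a finite part, equal to $-\mu/(1-m)$. Thus $s^2=c\,[h^2-(1+M)k^2]$, and (5.2) reduces to

$$F+\varepsilon l\beta-\frac{2b^2\omega(1-\omega)}{2\omega-1}\,\beta^2-2(k-h\beta)^2-\frac{2\mu(1+M)}{2\omega-1}\,k^2.$$

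Its stationary value gives, for fixed $l$,

$$\zeta_{p,l}-\zeta_p\simeq\varepsilon l^2B(\lambda),\qquad B=\frac{(2\omega-1)\big[2m\omega^2+2(1-m)(1-\omega)^2-\omega(1-\omega)\big]}{8b^2\big[m\omega^4+(1-m)(1-\omega)^4\big]}. \tag{5.3}$$

For small $\lambda$, $B=3/16-9\lambda/256+\dots$. Both coefficients agree with (1.3), which provides two further checks. The quadratic form above is negative definite, so $B>0$ and the exponents increase with $l$ for every $\lambda$. For large $\lambda$, $B\simeq1/(4F)$, and the splitting decreases as $l^2/(4\zeta_p)$.

## VI. DISCUSSION AND CONCLUSION

Equations (1.4) and (1.5) answer, for the slow ensemble in two dimensions, the large-$n$ question raised in [1]. In the scaling limit the anomaly is $\varepsilon\tilde\Delta_n=F(\lambda)-\lambda$, with $\lambda=2n\varepsilon$. It is negative and strictly decreasing for all $\lambda>0$, because $F'=h<1$. The change of sign of the two-loop approximation at $\lambda=16$ is an artifact of truncation.

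The lognormal law fails in the opposite direction: it predicts that $\zeta_p$ decreases for $\lambda>8$. In fact $F$ increases without bound, so the exponents do not saturate at orders $p\sim1/\varepsilon$. The dominant events are stacks of radial jets, two inward and two outward, which sharpen the scalar to the Hölder exponent $h$. For small $h$ they cost $b^4/(6\varepsilon h^2)$ per unit of $\ln r$. Balancing this cost against $ph$ produces the power $2/3$.

The theorem has definite limits. It gives the leading order in $\varepsilon$ at fixed $p\varepsilon$, and does not describe $p\to\infty$ at fixed $\varepsilon$. It is proved for the steady problem (1.2). Its transfer to the randomly forced problem of [1] relies on the RG statement that critical dimensions do not depend on the forcing. The reading of (1.7) as a list of loop coefficients, and formula (5.3), likewise rest on perturbative arguments.

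Finally, the closed form relies on the locality and conformal invariance of the action (2.6) at $\varepsilon=0$ in the plane. We have not obtained a corresponding formula in three dimensions or for the rapid-change ensemble.
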